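\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\MF}{\mathsf M}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\mult}{\operatorname{mult}}

\title{Teichm\"uller Modular Forms of Weight at Most Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Teichm\"uller modular forms of weight at most $5$ in every
genus: there are none of weight $1$, $2$, $3$ or $5$, and those of weight $4$
are the multiples of the theta series of $E_8$. We deduce this from a bound on
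the order of vanishing along the locus of rational curves with elliptic tails,
and apply it to effective divisors of small degree on $\M_g$. The bound is
reduced to genus $2$, where it becomes an interpolation problem for sixteen
points in $\PP^4$, which we solve $2$-adically.
\end{abstract}

\section{Vanishing along the flag locus}\label{s1}

Let $\M_g$ and $\Mb_{g,n}$ denote the moduli stacks of smooth curves and of
stable pointed curves over $\CC$, and $\lambda$ the determinant of the Hodge
bundle. For $g\geq 3$, the space of {\em Teichm\"uller modular forms} of weight
$k$ is
\[ T_{g,k}:=H^0(\M_g,\lambda^k)=H^0\big(\Mb_g,\lambda^k\big). \]
The second equality is the Koecher principle (see \cite{Ich}). It holds because
the boundary of $\M_g$ in its Satake compactification has codimension at least
$2$. Every Siegel modular form restricts to a Teichm\"uller form. In particular,
the theta series of the lattice $E_8$ gives an element $\theta\in T_{g,4}$.

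\begin{theorem}\label{T1}
For every $g\geq 3$,
\[ T_{g,1}=T_{g,2}=T_{g,3}=T_{g,5}=0 \qquad\text{and}\qquad
T_{g,4}=\CC\,\theta\neq 0 .\]
\end{theorem}

We will obtain this by expanding a form near the {\em flag curves}. For
$g\geq2$, consider the gluing morphism
\[ \iota\colon\ \Mb_{0,g+1}\times \big(\Mb_{1,1}\big)^g\longrightarrow \Mb_{g,1}, \]
which attaches elliptic tails at the first $g$ marked points of a rational
curve. Denote by $L$ the cotangent line at the remaining marked point, by
$L_1,\dots,L_g$ the cotangent lines to the rational curve at the points of
attachment, and by $\lambda_i$ the Hodge bundle of the $i$th tail. Recall
\cite{ACG} that $\iota$ is unramified, and that locally its image is given by
$t_1=\dots=t_g=0$, where $t_i$ is a smoothing parameter of the $i$th node. The
differential $dt_i$ generates the summand $L_i\otimes\lambda_i$ of the conormal
bundle, and $\iota^*\lambda=\lambda_1\otimes\dots\otimes\lambda_g$.

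Let $s$ be a non-zero section of $\lambda^k\otimes L^b$ on $\Mb_{g,1}$. Its
{\em multiplicity} $\mu(s)$ is the largest $\mu$ such that
$s\in(t_1,\dots,t_g)^\mu$. This number is the same at all points of the source
of $\iota$, since the source is smooth and connected. The coefficients of the
monomials $t^h=t_1^{h_1}\cdots t_g^{h_g}$ of degree $|h|=\mu(s)$ are global
sections, not all zero:
\begin{equation}\label{init}
\Phi_h\in H^0\big(\Mb_{0,g+1},\,L^b\otimes L_1^{h_1}\otimes\dots\otimes L_g^{h_g}\big)
\otimes \MF_{k+h_1}\otimes\dots\otimes\MF_{k+h_g}.
\end{equation}
Here $\MF_l=H^0\big(\Mb_{1,1},\lambda^l\big)$ is the space of modular forms of
weight $l$ for $SL_2(\ZZ)$.

\begin{theorem}\label{T2}
Let $g\geq2$ and $k,b\geq0$. Every non-zero section $s$ of
$\lambda^k\otimes L^b$ on $\Mb_{g,1}$ satisfies
\[ \mu(s)\leq b+c(k)\binom g2, \qquad\text{where}\qquad
c(k):=\begin{cases} 0 & \text{if } k\leq5,\\
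\lfloor 2k/5\rfloor & \text{if } k\geq 6.\end{cases} \]
\end{theorem}

Theorem~\ref{T1} is related to two lines of earlier work. For Siegel modular
forms, the spaces of small weight are known in all genera, by the work of Duke
and Imamo\u{g}lu \cite{DI}, Chenevier and Ta\"ibi \cite{CT}, and others. Those
results rest on Hecke operators and $L$-functions. They do not decide the
question on $\M_g$, which carries forms that are not restrictions of Siegel
forms (see \cite{Ich,CC}).

On $\M_g$ itself, the usual tool is the {\em slope} $a/b_0$ of an effective
class $a\lambda-b_0\delta_0-\sum_{i>0} b_i\delta_i$. A form of weight $k$
vanishing on the divisor of irreducible nodal curves gives a class of slope at
most $k$. Pandharipande's bound $a/b_0\geq 60/(g+4)$ \cite{Pa} therefore
excludes such forms when $g<60/k-4$. The slope conjecture of Harris and Morrison
\cite{HM}, even in its weak form $a/b_0>6$ (see \cite{CC}), would have excluded
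them for $k\leq 6$ and all $g$. However, Bakker and Grushevsky \cite{BG} have
shown that there are effective divisors of arbitrarily small slope when $g$ is
large. Thus no lower bound for slopes can exclude such forms in all genera, even
for $k=1$. To our knowledge, there was no positive weight $k$ for which
$T_{g,k}$ was known for all $g$.

The reason why Theorem~\ref{T2} sees more than slopes do is that $c(k)$ is not
linear in $k$. The coefficients $\Phi_h$ are rational functions of the positions
of the tails, and $c(k)$ bounds the order of their poles when two tails collide.
The bound $2k/5$ is linear, and gives back precisely the slope $60/(g+4)$. But
the order of a pole is an integer, so for $k\leq2$ there are no poles at all.
For $k=3,4,5$ the poles are excluded by a closer look at the same inequality.
The value $c(k)=0$ is impossible for $k=7$, and we leave the case $k=6$ open.

The use of flag curves to study divisors on $\Mb_g$ goes back to Eisenbud and
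Harris \cite{EH}. The view of boundary expansions of Teichm\"uller forms as
correlation functions on the sphere comes from conformal field theory (see
\cite{CC}).

Section~\ref{s2} translates the case $g=2$ into the language of binary sextics.
Sections~\ref{s3} and~\ref{s4} contain the consequences of Theorem~\ref{T2},
including Theorem~\ref{T1}. Theorem~\ref{T2} itself is derived in
Section~\ref{s5}.

\section{Example: $g=2$}\label{s2}

The relation between modular forms of genus $2$ and covariants of binary sextics
is due to Igusa \cite{Ig} and to Cl\'ery, Faber and van der Geer
\cite{CFG1,CFG2}. We need a pointed version of it, which we prove directly.

Let $U\subset\CC^6$ be the set of points $(x_1,\dots,x_6)$ with no three
coordinates equal. Over $U$ we have the family of stable curves
\[ y^2=(x-x_1)\cdots(x-x_6), \]
marked at the point at infinity where $y/x^3=1$. The bundles $\lambda$ and $L$
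are trivialized by $\omega:=\frac{dx}{y}\wedge\frac{x\,dx}{y}$ and by $d(1/x)$.
A section $s$ of $\lambda^k\otimes L^b$ on $\Mb_{2,1}$ therefore pulls back to
\[ P(x_1,\dots,x_6)\ \omega^k\otimes d(1/x)^b . \]
The complement of $U$ has codimension $2$, so $P$ is a polynomial. The family
dominates $\Mb_{2,1}$, so $P\neq0$ when $s\neq0$.

\begin{proposition}\label{P1}
Let $s\neq0$. The polynomial $P$ is symmetric, invariant under simultaneous
translation of the variables, and homogeneous of degree $3k+b$. Its degree in
each variable is at most $k+b/2$. Its multiplicity at the point $(0,0,0,1,1,1)$
is at least $k+\mu(s)/2$.
\end{proposition}

\begin{proof}
Permutations of the roots and translations of $x$ preserve the pointed curve and
both trivializations. The substitution $(x,y)\mapsto(\alpha x,\alpha^3y)$
multiplies $\omega$ by $\alpha^{-3}$ and $d(1/x)$ by $\alpha^{-1}$. This proves
the first statement.

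Next, fix distinct $x_1,\dots,x_5$, and put $x_6=-\epsilon^{-2}$, $\xi=1/x$,
$\eta=\epsilon y/x^3$. The curve becomes
\[ \eta^2=\big(\xi+\epsilon^2\big)\prod_{i\leq5}(1-x_i\xi), \]
marked at $(\xi,\eta)=(0,\epsilon)$. This family is smooth at $\epsilon=0$. The
differentials $d\xi/\eta$ and $\xi\,d\xi/\eta$ form a basis of its Hodge bundle,
and the first one generates $L$. We have
\[ \frac{dx}{y}=-\epsilon\,\frac{\xi\,d\xi}{\eta},\qquad
\frac{x\,dx}{y}=-\epsilon\,\frac{d\xi}{\eta}, \]
and $d(1/x)=\epsilon\,d\xi/\eta$ at the marked point. Hence
$\epsilon^{2k+b}P\big(x_1,\dots,x_5,-\epsilon^{-2}\big)$ is regular at
$\epsilon=0$, which is the second statement.

Finally, take general $a_1,\dots,a_6$, and put $x_i=t^2a_i$ for $i\leq3$ and
$x_i=1+t^2a_i$ for $i\geq4$. Along this arc $P$ vanishes to order exactly $2m$,
where $m$ is the multiplicity in question. The family has a stable model over
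the $t$-disk, whose central fiber is a flag curve. Its rational component is the
normalization of $y^2=x^3(x-1)^3$. Its two tails appear in the charts
\[ (x,y)=\big(t^2X,\,t^3Y\big)\qquad\text{and}\qquad (x,y)=\big(1+t^2X,\,t^3Y\big). \]
At the first node the local coordinates are $\sqrt x$ and $1/\sqrt X$, with
product $t$, and similarly at the second. Thus $s$ vanishes at $t=0$ to order at
least $\mu(s)$.

In these charts one sees that $t(x-1)\,dx/y$ tends to a non-zero holomorphic
differential on the first tail, and to zero on the other two components.
Likewise $tx\,dx/y$ survives only on the second tail. Hence $t^2\omega$
generates $\lambda$ at $t=0$, while $d(1/x)$ still generates $L$. We conclude
that $2m-2k\geq\mu(s)$.
\end{proof}

\begin{remark}
Igusa's cusp form $\chi_{10}$ has divisor $\delta_0+2\delta_1$, so that $k=10$,
$b=0$ and $\mu=4$. Its polynomial is a multiple of the discriminant
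$\prod_{i<j}(x_i-x_j)^2$, which has degree $30$, degree $10$ in each variable,
and multiplicity $12$. In this example the bounds of Proposition~\ref{P1} and of
Theorem~\ref{T2} are all attained.
\end{remark}

\section{Forms of small weight}\label{s3}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $1\leq k\leq5$, and let $s$ be the pull-back to $\Mb_{g,1}$ of a non-zero
element of $T_{g,k}$. Theorem~\ref{T2} with $b=0$ gives $\mu(s)=0$. Functions on
$\Mb_{0,g+1}$ are constant, so by \eqref{init} the restriction to flag curves is
an injective linear map
\[ \iota^*\colon\ T_{g,k}\longrightarrow \MF_k^{\otimes g}. \]
The target is zero for $k=1,2,3,5$. For $k=4$ it is spanned by
$E_4^{\otimes g}$, where $E_4$ is the Eisenstein series. The Jacobian of a flag
curve with smooth tails is the product of these tails, and so
$\iota^*\theta=E_4^{\otimes g}\neq0$.
\end{proof}

The vanishing persists for sections with a marked point, in a range linear
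in~$g$.

\begin{theorem}\label{T3}
Let $g\geq2$. Then $H^0\big(\Mb_{g,1},\lambda^k\otimes L^b\big)=0$ for
$k=1,2,3$ and $0\leq b<(4-k)g$, as well as for $k=5$ and $0\leq b<g$.
\end{theorem}

\begin{proof}
Let $s\neq0$, and pick $h$ with $\Phi_h\neq0$. Then $\MF_{k+h_i}\neq0$ for all
$i$. This forces $h_i\geq4-k$ when $k=1,2,3$, and $h_i\geq1$ when $k=5$. On the
other hand, $h_1+\dots+h_g=\mu(s)\leq b$ by Theorem~\ref{T2}.
\end{proof}

\begin{remark}
The curves of genus $10$ which lie on K3 surfaces form a divisor of class
$7\lambda$ in $\M_{10}$ \cite{CU,FP}. Thus $T_{10,7}\neq0$, although $\MF_7=0$.
The restriction $\iota^*$ is therefore not injective in weight~$7$.
\end{remark}

\section{Divisors of small degree}\label{s4}

For $g\geq3$ the Picard group of the stack $\M_g$ is freely generated by
$\lambda$ \cite{AC}. We say that a divisor of class $k\lambda$ has {\em degree}
$k$, and denote by $\Theta$ the divisor of $\theta$ on $\M_g$.

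Note that $T_{g,0}=\CC$, since $\Mb_g$ is proper. Also $T_{g,k}=0$ for $k<0$.
Indeed, for a non-zero $F$ of such weight, $F^4\theta^{-k}$ would be a non-zero
constant on $\Mb_g$, whereas $\iota^*\theta$ has zeros. Hence non-zero effective
divisors have positive degree.

\begin{corollary}\label{C1}
For every $g\geq3$, the least degree of a non-zero effective divisor on $\M_g$
is~$4$, and it is attained only by $\Theta$. Every non-zero effective divisor of
degree at most $9$, other than $2\Theta$, is reduced and irreducible.
\end{corollary}

\begin{proof}
The first claim is immediate from Theorem~\ref{T1}. Suppose that a divisor of
degree at most $9$ is the sum of two non-zero effective divisors. Each summand
has degree at least $4$, and hence at most $5$. By Theorem~\ref{T1}, both are
equal to $\Theta$.
\end{proof}

For example, let $J\in T_{g,8}$ be the difference of the theta series of
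$E_8\oplus E_8$ and $D_{16}^+$. It is non-zero for $g\geq5$, by Grushevsky and
Salvati Manni \cite{GSM}. It is not proportional to $\theta^2$, because
$\iota^*J=0$. Thus $J$ cuts out a reduced irreducible divisor on $\M_g$ for
every $g\geq5$.

The next statement shows what remains of the weak slope conjecture for integral
classes.

\begin{corollary}\label{C2}
Let $g\geq3$, and let $a\lambda-b_0\delta_0-\sum_{i>0}b_i\delta_i$, with integer
coefficients and $b_0\geq1$, be the class of an effective integral divisor on
$\Mb_g$. Then
\[ a\geq6\qquad\text{and}\qquad
12\,b_0\leq a+\Big\lfloor\frac{2a}5\Big\rfloor\frac{g-1}2 . \]
\end{corollary}

\begin{proof}
The divisor defines a non-zero element of $T_{g,a}$ vanishing to order at least
$b_0$ along $\delta_0$. In particular $a\geq0$. Each coefficient $\Phi_h$ of its
pull-back to $\Mb_{g,1}$ vanishes to order at least $b_0$ at the cusp of each
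factor $\Mb_{1,1}$. If $\Phi_h\neq0$, this implies $a+h_i\geq12b_0$ for all $i$.
By Theorem~\ref{T2},
\[ g(12b_0-a)\leq |h|\leq c(a)\binom g2 .\]
This is impossible for $a\leq5$, and is the required inequality for $a\geq6$.
\end{proof}

\begin{remark}
Omitting the integer part, one recovers the bound $a/b_0\geq60/(g+4)$ of
\cite{Pa}. The hyperelliptic divisor $9\lambda-\delta_0-3\delta_1$ in genus $3$
gives an equality.
\end{remark}

\section{Derivation of Theorem~\ref{T2}}\label{s5}

We treat the case $g=2$ in parts A--D, and reduce the general case to it in
parts E--G.

\medskip\noindent{\bf A.}
A homogeneous translation-invariant polynomial in $x_1,\dots,x_6$ is a form on
the projectivization $\PP^4$ of $\CC^6/\CC(1,\dots,1)$. This space contains six
{\em coordinate points}, represented by the basis vectors, and ten {\em triple
points}, represented by the permutations of $(0,0,0,1,1,1)$. A form of degree
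$w$ has degree at most $d$ in the variable $x_i$ exactly when its multiplicity
at the $i$th coordinate point is at least $w-d$. Thus Proposition~\ref{P1}
produces a form with prescribed multiplicities at sixteen points.

Put $x_6=0$. The sixteen points are then represented by the vectors
$v\in\{0,1\}^5$ whose sum of entries $|v|$ is odd. Those with $|v|=1$ or $5$ are
the coordinate points, and those with $|v|=3$ are the triple points. In the
affine coordinates
\[ y_j:=\frac{x_j}{x_1+\dots+x_5},\qquad j=1,\dots,4, \]
they become $p_v=(v_1,\dots,v_4)/|v|$. These points have coordinates in the ring
$\ZZ_{(2)}$ of fractions with odd denominators, and {\em their reductions modulo
$2$ are exactly the sixteen points of $\FF_2^4$}.

Bounding multiplicities by specializing the points is a classical method (see
Nagata \cite{Na}, and \'Evain \cite{Ev} for $r^n$ general points in $\PP^n$).
Our points cannot be moved, and reduction modulo $2$ takes the place of the
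specialization.

\begin{proposition}\label{P2}
Let $w$, $m$, $m'$ be integers. Let $F\in\CC[y_1,\dots,y_4]$ be a non-zero
polynomial of degree at most $w$, with multiplicity at least $m$ at the triple
points and at least $m'$ at the coordinate points. Then:
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $10m+6m'\leq8w$;
\item[$(ii)$] if $m+m'>w$, then $F$ is divisible by $y_1$;
\item[$(iii)$] $(w,m,m')\neq(2a+1,\,a,\,a+1)$ for every integer $a\geq0$;
\item[$(iv)$] $(w,m,m')\neq(2a,\,a,\,a)$ for every integer $a\geq1$.
\end{enumerate}
\end{proposition}

\noindent{\bf B.}
Let us prove (i)--(iii). The conditions on $F$ are linear equations with
rational coefficients, so their solution space has a rational basis. It is
therefore enough to consider $F\in\ZZ_{(2)}[y]$ whose reduction $\bar F$ modulo
$2$ is non-zero. Multiplicities do not decrease under reduction.

We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. It says that
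a non-zero polynomial $f$ of degree at most $w$ in $n$ variables over a field
satisfies
\[ \sum_{p\in A^n}\mult_pf\leq w\,|A|^{n-1} \]
for every finite subset $A$ of the field. Applying it to $\bar F$ and $A=\FF_2$
gives (i).

The hyperplane $y_1=0$ contains four triple points and four coordinate points,
which reduce to the eight points of $\FF_2^3$. If the restriction of $F$ to this
hyperplane is non-zero, we divide it by the largest possible power of $2$ and
reduce. The same lemma gives $4m+4m'\leq4w$. This proves (ii).

For the remaining parts, put $Q_j:=y_j^2-y_j$, and consider the products
\[ Q^\alpha y^S:=\prod_{j=1}^4Q_j^{\alpha_j}\prod_{j\in S}y_j,\qquad
\alpha\in\ZZ_{\geq0}^4,\quad S\subset\{1,2,3,4\}. \]
Every monomial is the top-degree term of exactly one of them. Hence, over
$\ZZ_{(2)}$ or $\FF_2$, those with $2|\alpha|+|S|\leq w$ form a basis of the
polynomials of degree at most $w$. We call $|\alpha|$ the {\em level} of
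$Q^\alpha y^S$. Then:
\begin{itemize}
\item[$(*)$] {\em A polynomial over $\FF_2$ with multiplicity at least $a$ at
all points of $\FF_2^4$ has no terms of level less than $a$.}
\end{itemize}
Indeed, write it as $\sum_\alpha Q^\alpha\ell_\alpha$, where each $\ell_\alpha$
is multilinear, i.e., a combination of the $y^S$. Suppose that the lowest level
$r$ which occurs is less than $a$. Since $Q_1,\dots,Q_4$ are local coordinates
at every point of $\FF_2^4$, all $\ell_\alpha$ with $|\alpha|=r$ vanish on
$\FF_2^4$. A multilinear polynomial with this property is zero, which is a
contradiction.

In the situation excluded in (iii), the statement $(*)$ and the bound on the
degree give $\bar F=\sum_{|\alpha|=a}Q^\alpha\ell_\alpha$ with
$\deg\ell_\alpha\leq1$. Since the multiplicity at the coordinate points exceeds
$a$, each $\ell_\alpha$ vanishes at their reductions. These include the origin
and the four basis vectors of $\FF_2^4$. Hence $\bar F=0$, and (iii) follows.

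\medskip\noindent{\bf C.}
Part (iv) fails modulo $2$, where every form of degree $a$ in $Q_1,\dots,Q_4$
satisfies the conditions. We have to show that none of these solutions lifts to
characteristic zero.

The values $Q_j(p_v)=v_j(1-|v|)/|v|^2$ are divisible by $2$. Evaluation of
multilinear polynomials at the sixteen points is bijective modulo $2$, and hence
over $\ZZ_{(2)}$. So there are multilinear $R_j\in\ZZ_{(2)}[y]$ such that
\[ G_j:=Q_j-2R_j,\qquad j=1,\dots,4, \]
vanish at all the points $p_v$.

Let us compute $R_j$ modulo $2$. The number $Q_j(p_v)/2$ is odd exactly when
$v_j=1$ and $|v|=3$. The condition $|v|=3$ means that two or three of
$v_1,\dots,v_4$ are equal to $1$, or equivalently, that
$\sum_{i<l\leq4}v_iv_l$ is odd. Thus $R_j$ agrees on $\FF_2^4$ with the function
$y_j\sum_{i<l}y_iy_l$, and therefore
\begin{equation}\label{R}
R_j\equiv\sum_{S\ni j,\ |S|=2}y^S+\sum_{S\ni j,\ |S|=3}y^S \pmod 2 .
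\end{equation}

Suppose now that $F\in\ZZ_{(2)}[y]$, with $\bar F\neq0$, has degree at most $2a$
and multiplicity at least $a\geq1$ at all sixteen points. Write
\[ F=f(Q_1,\dots,Q_4)+V, \]
where $f$ is a form of degree $a$, and $V$ has degree at most $2a$ and consists
of terms of level less than $a$. By $(*)$, $f\neq0$. As $a\geq1$, the partial
derivatives $\partial_jf$ are not all zero. Let $2^\nu$ be the largest power of
$2$ which divides all of them, and put $f_j:=2^{-\nu}\partial_jf$. These are
forms of degree $a-1$ over $\ZZ_{(2)}$, {\em not all divisible by $2$}.

We compare $F$ with $f(G_1,\dots,G_4)$, which also has multiplicity at least $a$
at all sixteen points. Let $D^\beta=\partial^\beta/\beta!$ denote the divided
derivatives, which preserve integrality. By Taylor's formula,
\[ f(G)-f(Q)=\sum_{\beta\neq0}(-2)^{|\beta|}\,R^\beta\,\big(D^\beta f\big)(Q). \]
If $\beta_j>0$, then $\beta_jD^\beta f=2^\nu D^{\beta-e_j}f_j$, where $e_j$ is
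the $j$th unit multi-index. So the term indexed by $\beta$ is divisible by $2$
to the power $\nu+|\beta|-\operatorname{ord}_2(\beta_j)$. This exponent equals
$\nu+1$ for $\beta=e_j$ and $\beta=2e_j$, and is at least $\nu+2$ in all other
cases. It follows that $f(G)-f(Q)=2^{\nu+1}H$, where $H\in\ZZ_{(2)}[y]$ and
\begin{equation}\label{H}
H\equiv\sum_{j=1}^4f_j(Q)\,R_j+\sum_{j=1}^4(\partial_jf_j)(Q)\,R_j^2\pmod2 .
\end{equation}

The polynomial $F-f(G)=V-2^{\nu+1}H$ has multiplicity at least $a$ at all
sixteen points. We claim that $V$ is divisible by $2^{\nu+1}$. Otherwise, divide
this polynomial by the largest power of $2$ dividing $V$, and reduce modulo $2$.
The result is non-zero and consists of terms of level less than $a$, contrary
to~$(*)$. Thus $V=2^{\nu+1}V'$. By $(*)$ again, the reduction of $V'-H$ has no
terms of level less than $a$.

Consider in this reduction the terms $Q^\alpha y^S$ with $|\alpha|=a-1$ and
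$|S|=3$. They have degree $2a+1$, so they do not occur in $V'$. They do not
occur in the second sum in \eqref{H} either. Indeed, $\partial_jf_j$ is a form
of degree $a-2$ (zero if $a=1$), and by \eqref{R}, $R_j^2$ is congruent to a sum
of products $\prod_{i\in T}(Q_i+y_i)$ with $|T|\leq3$. A term of such a product
with three factors $y_i$ has no factor $Q_i$, and so contributes in level $a-2$.

Only the first sum in \eqref{H} remains. By \eqref{R}, we obtain
\[ \sum_{j\in S}f_j\equiv0\pmod2\qquad\text{for each of the four subsets $S$ with } |S|=3 .\]
Adding the four congruences gives $f_1+f_2+f_3+f_4\equiv0$. Subtracting each of
them from this one gives $f_j\equiv0$ for all $j$. This contradicts the choice
of $\nu$, and completes the proof of Proposition~\ref{P2}.

\medskip\noindent{\bf D.}
We now bring in the symmetry of $P$.

\begin{proposition}\label{P3}
Let $d$ be an integer, and let $P(x_1,\dots,x_6)$ be a non-zero symmetric
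translation-invariant form of degree $w$. Suppose that $P$ has degree at most
$d$ in each variable, and multiplicity at least $d+1$ at the triple points. Then
$w\geq2d+7$.
\end{proposition}

\begin{proof}
Proposition~\ref{P2}(ii) applies with $m=d+1$ and $m'=w-d$. It shows that $P$ is
divisible by $x_1-x_6$. By symmetry, $P$ is divisible by
$\Delta:=\prod_{i<j}(x_i-x_j)$. This polynomial has degree $15$, degree $5$ in
each variable, multiplicity $6$ at the triple points, and multiplicity $10$ at
the coordinate points.

Put $a:=d-5\geq0$ and $e:=w-2d-5$. Then $P/\Delta$ has degree $2a+e$,
multiplicity at least $a$ at the triple points, and multiplicity at least $a+e$
at the coordinate points. Part (i) of Proposition~\ref{P2} gives $e\geq0$, and
part (iii) gives $e\neq1$. If $e=0$, then $a=0$ by part (iv), so that $P$ is a
constant multiple of $\Delta$. This is impossible, since $\Delta$ is
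skew-symmetric. Hence $e\geq2$.
\end{proof}

Let $s$ be a non-zero section of $\lambda^k\otimes L^b$ on $\Mb_{2,1}$, with
$\mu=\mu(s)$ and polynomial $P$. By Proposition~\ref{P1}, the degree of $P$ is
$w=3k+b$. Its multiplicity is at least $k+\mu/2$ at the triple points, and at
least $2k+b/2$ at the coordinate points. Proposition~\ref{P2}(i) gives
\[ 10\Big(k+\frac\mu2\Big)+6\Big(2k+\frac b2\Big)\leq8(3k+b),
\qquad\text{that is,}\qquad \mu-b\leq\frac{2k}5 .\]
Since $\mu-b$ is an integer, $\mu\leq b+\lfloor2k/5\rfloor$.

Suppose moreover that $\mu>b$, and put $d:=k+\lfloor b/2\rfloor$. Then $P$ has
degree at most $d$ in each variable, and multiplicity greater than $d$ at the
triple points. By Proposition~\ref{P3},
\[ 7\leq w-2d=k+b-2\lfloor b/2\rfloor\leq k+1, \]
and so $k\geq6$. This proves Theorem~\ref{T2} for $g=2$.

\begin{remark}
Let $\bar x$ be the mean of the $x_i$. The Segre cubic $\sum(x_i-\bar x)^3$ is
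singular at the triple points. Its product with $\Delta^2$ satisfies the
hypotheses of Proposition~\ref{P3} with $d=13$ and $w=33=2d+7$. So that
proposition is sharp, and this is where our argument stops in weight~$6$.
\end{remark}

\noindent{\bf E.}
To pass to higher genus, we need to know which Taylor coefficients along a
boundary stratum are globally defined. Let $Y\to\Mb_{g,1}$ be a gluing morphism,
where $Y$ is a product of moduli stacks of stable pointed curves. Let
$u_1,\dots,u_r$ be local smoothing parameters of the nodes created by the
gluing. Each $u_i$ is defined up to an invertible factor. Its differential
generates the line bundle $N_i$ on $Y$, the tensor product of the two cotangent
lines at the $i$th node.

Complete the $u_i$ to local coordinates $(u,z)$, and expand a section $s$ of a
line bundle $\mathcal E$ in a local frame:
\[ s=\sum_\alpha s_\alpha(z)\,u^\alpha . \]
Order the multi-indices componentwise. Call $\alpha$ a {\em corner} of $s$ if it
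is minimal among the multi-indices with $s_\alpha\not\equiv0$.

The condition that $s_\beta\equiv0$ for all $\beta\leq\alpha$ means that $s$
lies in the ideal $I_\alpha:=\big(u_1^{\alpha_1+1},\dots,u_r^{\alpha_r+1}\big)$.
This ideal does not depend on the choices. Since $Y$ is smooth and connected,
the condition holds either at all points of $Y$ or at none. Hence the set of
corners depends neither on the choices nor on the point. If $\alpha$ is a
corner, then $s\equiv s_\alpha u^\alpha$ modulo $I_\alpha$, while
$u_iu^\alpha\in I_\alpha$ for all $i$. Therefore {\em the coefficient at a
corner $\alpha$ is a non-zero global section of
$\mathcal E|_Y\otimes N_1^{\alpha_1}\otimes\dots\otimes N_r^{\alpha_r}$.}

\medskip\noindent{\bf F.}
Let now $g\geq3$, and let $s$ be a non-zero section of $\lambda^k\otimes L^b$ on
$\Mb_{g,1}$. Put $\mu=\mu(s)$ and $c=c(k)$. Denote by
$D_{ij}\subset\Mb_{0,g+1}$ the boundary divisor along which the $i$th and $j$th
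points lie on a separate rational component with no other marked points. We claim
that, {\em for $|h|=\mu$ and $1\leq i<j\leq g$, the coefficient $\Phi_h$
vanishes along $D_{ij}$ to order at least $h_i+h_j-c$.}

Take $\{i,j\}=\{1,2\}$, and work near a general point of
$D_{12}\times\big(\Mb_{1,1}\big)^g$. The corresponding curve has one more node,
with smoothing parameter $u$. This node separates from the rest a flag curve of
genus $2$, which carries the first two tails. Expand
\[ s=\sum_{h,n}s_{h,n}(z)\,t_1^{h_1}\cdots t_g^{h_g}\,u^n . \]
Only terms with $|h|\geq\mu$ occur. For $|h|=\mu$, the series
$\sum_ns_{h,n}u^n$ represents $\Phi_h$ in a local frame. Fix $h$ and $n$ with
$|h|=\mu$ and $s_{h,n}\not\equiv0$. We must show that $h_1+h_2\leq n+c$.

Apply part E to the stratum $u=t_3=\dots=t_g=0$, that is, to
\[ Y=\Mb_{2,1}\times Y',\qquad Y':=\Mb_{0,g}\times\big(\Mb_{1,1}\big)^{g-2}. \]
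The monomial $u^nt_3^{h_3}\cdots t_g^{h_g}$ occurs in $s$. Hence there is a
corner
\[ (n',h_3',\dots,h_g')\leq(n,h_3,\dots,h_g). \]
Its coefficient is a non-zero section on $Y$ of the external product of
$\lambda^k\otimes L^{n'}$ on $\Mb_{2,1}$ with a line bundle on $Y'$. Restricting
it to $\Mb_{2,1}$ times a general point of $Y'$, we obtain a non-zero section
$s'$ of $\lambda^k\otimes L^{n'}$ on $\Mb_{2,1}$.

Every monomial in $t_1$, $t_2$ which occurs in this coefficient has degree at
least
\[ \mu-h_3'-\dots-h_g'\ \geq\ \mu-h_3-\dots-h_g\ =\ h_1+h_2 . \]
So $\mu(s')\geq h_1+h_2$. By the case $g=2$,
\[ h_1+h_2\leq\mu(s')\leq n'+c\leq n+c, \]
as claimed.

\medskip\noindent{\bf G.}
Finally, pick $h$ with $|h|=\mu$ and $\Phi_h\neq0$. Apply to $\Phi_h$ a suitable
linear functional on $\MF_{k+h_1}\otimes\dots\otimes\MF_{k+h_g}$. We obtain a
non-zero section $\varphi$ of
$L^b\otimes L_1^{h_1}\otimes\dots\otimes L_g^{h_g}$ on $\Mb_{0,g+1}$, which
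vanishes along each $D_{ij}$ to order at least $h_i+h_j-c$.

Place the marked point at $x=\infty$ and the points of attachment at
$x=x_1,\dots,x_g$. Then
\[ \varphi=\phi(x_1,\dots,x_g)\ d(1/x)^b\otimes
\bigotimes_{i=1}^g\big(dx|_{x_i}\big)^{h_i}, \]
where $\phi$ is a non-zero rational function, regular away from the diagonals.
Rescaling $x$ does not change the pointed curve, so $\phi$ is homogeneous of
degree $b-\mu$.

At a general point of the diagonal $x_i=x_j$, the difference $x_i-x_j$ is a
local equation of $D_{ij}$. The coordinate on the new component is
$(x-x_j)/(x_i-x_j)$. Thus $L_i$ and $L_j$ are generated there by
$dx/(x_i-x_j)$, while the other trivializations remain valid. By part F, the
function $(x_i-x_j)^{h_i+h_j}\phi$ vanishes along this diagonal to order at
least $h_i+h_j-c$. In other words, $\phi$ has a pole of order at most $c$.

It follows that
\[ \phi(x_1,\dots,x_g)\prod_{i<j}(x_i-x_j)^c \]
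is a non-zero homogeneous polynomial. Its degree $b-\mu+c\binom g2$ is therefore
non-negative, which proves Theorem~\ref{T2}.

\end{document}
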